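\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Cc}{\mathscr{C}}
\newcommand{\Ec}{\mathscr{E}}
\newcommand{\ddc}{{\rm dd}^c}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Tub}{{\rm Tub}}
\newcommand{\bif}{{\rm bif}}

\title[Exponential equidistribution of orbit relations]{Exponential equidistribution of orbit relations in families of rational maps}
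\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(f_\lambda)$ be an algebraic family of rational maps of degree $d\geq 2$ with marked points $a_1,\ldots,a_p$. We prove that the codimension $p$ loci defined by the relations $f_\lambda^{n_i}(a_i)=f_\lambda^{m_i}(a_i)$, $m_i<n_i$, equidistribute towards the product of the activity currents of the $a_i$ when $\min n_i$ tends to infinity. The convergence is exponentially fast away from the parameters where the exceptional set jumps. This extends to every codimension, and quantifies, a theorem of Dujardin-Favre. In particular, postcritically finite rational maps with arbitrary orbit relations equidistribute exponentially fast towards the bifurcation measure.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Lambda$ be a smooth irreducible complex quasi-projective variety of dimension $k$ and let $(f_\lambda)_{\lambda\in\Lambda}$ be an algebraic family of rational maps of $\P^1$ of degree $d\geq 2$. A \emph{marked point} is a regular map $a:\Lambda\to\P^1$. Write $a^{[n]}(\lambda):=f_\lambda^n(a(\lambda))$ and let $\omega$ be the Fubini-Study form. The \emph{activity current}
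$$T_a:=\lim_{n\to\infty}d^{-n}(a^{[n]})^*\omega$$
is supported by the set where the sequence $(a^{[n]})$ is not normal. When all the critical points are marked, the sum of their activity currents is DeMarco's \emph{bifurcation current} $T_\bif$ \cite{DeM}. Its powers were introduced by Bassanelli-Berteloot \cite{BB}, and its top power on the moduli space of rational maps is the \emph{bifurcation measure}. These currents are expected to govern the distribution of the parameters at which marked points have finite orbits. There are two cases to consider.

The first one is that of a single relation. Denote by $\Ec_\lambda$ the set of exceptional points of $f_\lambda$ which persist in the family, and by $\Lambda^0$ the dense Zariski open set where $f_\lambda$ has no other exceptional point, see Section \ref{s:prelim}. For $0\leq m<n$, let $H(a,m,n)$ be the divisor $\{a^{[n]}=a^{[m]}\}$, from which we remove the components where $a(\lambda)\in\Ec_\lambda$. Put
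$$\Delta(m,n):=d^n+(1-e)d^m,$$
where $e\in\{0,1,2\}$ is the number of points of $\Ec_\lambda$ fixed by $f_\lambda^{n-m}$. The convergence
\begin{equation}\label{eq:DF}
\lim_{n\to\infty}\frac{[H(a,m,n)]}{\Delta(m,n)}=T_a
\end{equation}
goes back to Levin \cite{Lev} for the centers of the Mandelbrot set. Dujardin-Favre \cite{DF} proved it for marked critical points in quasi-projective families, under a technical assumption. See also Okuyama \cite{Oku14} for periodic critical points.

The second case is that of $p\geq 2$ simultaneous relations. The problem is to decide whether the intersection of the divisors $H(a_i,m_i,n_i)$ equidistributes towards $T_{a_1}\wedge\cdots\wedge T_{a_p}$, see the survey \cite{Duj}. It does not reduce to \eqref{eq:DF}: the intersection of currents is not continuous, and our divisors may be very tangent or meet in excess dimension. Favre-Gauthier \cite{FG} treated postcritically finite polynomials by arithmetic methods. The theorems of Yuan-Zhang \cite{YZ} and Gauthier \cite{Gau} give the equidistribution of generic Galois orbits of postcritically finite rational maps. These results concern finite sets of parameters in families defined over a number field, and give no rate. Exponential rates were obtained by Favre--Rivera-Letelier \cite{FRL} for unicritical polynomials and by Gauthier-Vigny \cite{GV17} for centers of hyperbolic components of polynomials. Gauthier-Okuyama-Vigny \cite{GOV} obtained them for centers of hyperbolic components of disjoint type of rational maps and, in any codimension, for loci of neutral cycles averaged over the multipliers. See \cite{Oku26} for recent work on polynomial families.

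Here we settle the problem in every codimension and for every algebraic family over $\C$. Let $Z$ be the sum of the components of codimension $p$ of $\bigcap_{i=1}^p H(a_i,m_i,n_i)$, with their intersection multiplicities. Let $Z^\pitchfork$ be the part of $Z$ along which the supports of the $p$ divisors are generically smooth and transverse. If one of the relations holds identically, the corresponding activity current vanishes and we put $Z=Z^\pitchfork=0$.

\begin{theorem}\label{t:main}
Let $(f_\lambda)_{\lambda\in\Lambda}$ be an algebraic family of rational maps of degree $d\geq2$ and let $a_1,\ldots,a_p$ be marked points, $1\leq p\leq k$. Given integers $0\leq m_i<n_i$, put $n_*:=\min n_i$ and $\Delta:=\prod\Delta(m_i,n_i)$, and let $Q$ be any cycle with $Z^\pitchfork\leq Q\leq Z$. Then $\Delta^{-1}[Q]$ converges to $T_{a_1}\wedge\cdots\wedge T_{a_p}$ on $\Lambda$ as $n_*$ tends to infinity.

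Moreover, for every compact set $K\subset\Lambda^0$ there is $0<\xi<1$, and for every $0<\alpha\leq1$ there is $A_\alpha>0$, both independent of the $m_i,n_i$ and of $Q$, such that
$$\Big|\Big\langle\frac{[Q]}{\Delta}-T_{a_1}\wedge\cdots\wedge T_{a_p},\Phi\Big\rangle\Big|\leq A_\alpha\,\xi^{\alpha n_*}\|\Phi\|_{\Cc^\alpha}$$
for every $(k-p,k-p)$-form $\Phi$ of class $\Cc^\alpha$ supported by $K$.
\end{theorem}

The marked points need not be critical, the periods $n_i-m_i$ may be bounded or not, and the $n_i$ may grow at unrelated speeds. To our knowledge, the rate is new in this generality even for $p=1$. Our constant $\xi$ is far from optimal, and we obtain no rate near $\Lambda\setminus\Lambda^0$.

\begin{corollary}\label{c:main}
Assume that the critical points $c_1,\ldots,c_{2d-2}$ are marked. Let $Z_{\rm crit}$ be the sum of the cycles $Z$ associated with all the $p$-tuples $(c_{j_1},\ldots,c_{j_p})$ with distinct indices. Then $\Delta^{-1}[Z_{\rm crit}]$ converges to $T_\bif^p$. On compact subsets of $\Lambda^0$ the convergence is exponentially fast, and the non-transverse components have mass $O(\xi^{n_*}\Delta)$.
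\end{corollary}

For $p=2d-2$, this concerns the postcritically finite maps, strictly preperiodic critical orbits being allowed. In this case $\Lambda^0$ contains the support of the limit, because an exceptional point is a critical point in an attracting cycle.

\smallskip

The plan of the proof comes from the work of de Th\'elin-Dinh-Kaufmann \cite{DDK} on periodic points of endomorphisms of $\P^k$. They cut $f^n$ into a long part and a short part, of orders about $(1-\zeta)n$ and $\zeta n$. They control the short inverse branches at an exponentially small scale, after discarding a postcritical hypersurface of exponentially large degree. In the same way, we read the relation $a^{[n]}=a^{[m]}$ as saying that $a^{[n-J]}$, with $J\simeq\zeta n$, hits one of about $d^J$ inverse branches. As functions of $\lambda$, these branches move much more slowly than $a^{[n-J]}$, and most pairs of them are separated at an exponentially small scale (Section \ref{s:branch}). The hypersurface where they ramify is discarded using the mass estimate of \cite{DDK}.

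In \cite{DDK}, a lower bound for the number of solutions becomes an equality by B\'ezout's theorem. This gives no rate in a non-compact parameter space. We use instead a two-sided estimate for slowly moving targets on a compact curve, which is uniform in the curve (Section \ref{s:targets}). We then add the relations one at a time, by increasing $n_i$. This is possible because the curves cut out by the earlier relations have a genus exponentially smaller than the adjunction formula suggests (Section \ref{s:transverse}).

\section{Notations and preliminaries}\label{s:prelim}

We normalize $\ddc$ by $\ddc\log|t|=\delta_0$ and denote by $\omega$ the Fubini-Study form of mass 1 on any projective space. The chordal distance on $\P^1$ is $[z,b]$. The sign $\lesssim$ denotes an inequality up to a multiplicative constant. Outside Section \ref{s:targets}, this constant may depend on the family, the marked points and a given compact set, but never on the orders of the iterates or on the curves considered.

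A point $z$ is \emph{exceptional} for $f_\lambda$ if $f_\lambda^{-2}(z)=\{z\}$. There are at most two such points, and they are superattracting, hence simple, fixed points of $f_\lambda^2$. The pairs $(\lambda,z)$ with this property form an algebraic set. The union $\Ec$ of its components which dominate $\Lambda$ is therefore an unramified cover of $\Lambda$, possibly empty, with fibers $\Ec_\lambda$. The other components project onto $\Lambda\setminus\Lambda^0$.

Put $\omega_{a,N}:=(a^{[N]})^*\omega$. The standard construction of Green currents \cite{DS,DF} gives
\begin{equation}\label{eq:green}
d^{-N}\omega_{a,N}=a^*\omega+\ddc g_{a,N},\qquad T_a=a^*\omega+\ddc g_a,
\end{equation}
where $g_a$ is locally H\"older continuous and $g_a-g_{a,N}=O(d^{-N})$ locally uniformly.

Both $T_a$ and $H(a,m,n)$ vanish on the open set where $a(\lambda)$ is attracted by $\Ec_\lambda$. Theorem \ref{t:main} is also local for the Zariski topology. So we assume from now on that:
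\begin{itemize}
\item no relation holds identically and $a_i(\lambda)\notin\Ec_\lambda$ for all $i$ and $\lambda$;
\item $\Lambda$ is a closed subvariety of some $\C^M\subset\P^M$, with trivial tangent bundle;
\item $f$ and the $a_i$ have homogeneous lifts with polynomial coefficients, and $\Ec$ is defined by a binary form with polynomial coefficients.
\end{itemize}
The lifts of $f^N$ and $a^{[N]}$ then have degree $\lesssim d^N$ in $\lambda$. The resultant of the lift of $f$ is an invertible regular function, so
\begin{equation}\label{eq:growth}
|g_a-g_{a,N}|\lesssim d^{-N}\log(2+|\lambda|)\quad\text{on }\Lambda.
\end{equation}

Let $K_0\subset\Lambda^0$ be compact. Fix $\epsilon_0>0$ so small that, for $\lambda$ near $K_0$, the map $f_\lambda$ at least halves the distance to $\Ec_\lambda$ on the $3\epsilon_0$-neighborhood of $\Ec_\lambda$. By convention, the distance to the empty set is infinite.

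\begin{lemma}\label{l:spread}
There are $c_0,C_0>0$ such that, if $\lambda\in K_0$ and $\dist(w,\Ec_\lambda)\geq\epsilon_0$, then every disc of radius $e^{-C_0j}$ contains $\lesssim e^{-c_0j}d^j$ points of $f_\lambda^{-j}(w)$, counted with multiplicity.
\end{lemma}
\begin{proof}
A rational map has at most two totally ramified points. Hence, a point at which $f_\lambda^3$ has local degree $d^3$ is exceptional. By compactness, there is $r_0>0$ such that a set of diameter at most $r_0$, at distance at least $\epsilon_0$ from $\Ec_\lambda$, contains at most $d^3-1$ points of each fiber of $f_\lambda^3$. All the iterated preimages of $w$ are at distance at least $\epsilon_0$ from $\Ec_\lambda$. If $C_0$ is large, the first $j$ images of our disc have diameter at most $r_0$. So the disc contains at most $d^2(d^3-1)^{j/3}$ points of $f_\lambda^{-j}(w)$.
\end{proof}

Denote by $\Tub(V;r)$ the $r$-neighborhood of $V$. The following estimate is \cite[Proposition 3.1]{DDK}. If $\nu=(\omega+\ddc u)^k$ on $\P^k$, with $u$ H\"older continuous and $\omega$-p.s.h., then there is $\kappa_0\geq1$ such that $\nu(\Tub(V;D^{-\kappa_0}))\leq D^{-1}$ for every proper subvariety $V$ of degree at most $D$. We need a local version.

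\begin{lemma}\label{l:tube}
Let $\nu:=T_{a_1}\wedge\cdots\wedge T_{a_j}\wedge\omega^{k-j}$ with $0\leq j\leq p$. There is $\kappa_0\geq1$ such that $\nu(K_0\cap\Tub(V;D^{-\kappa_0}))\lesssim D^{-1}$ whenever $V\subsetneq\Lambda$ is defined by a polynomial of degree at most $D$.
\end{lemma}
\begin{proof}
Near a given point, use as coordinates a finite linear projection $x:\Lambda\to\C^k$ which is \'etale at this point. It maps $V$ into a hypersurface of degree $\lesssim D$. After rescaling, $\nu\leq(\ddc v)^k$ near the closed unit ball, with $v$ p.s.h.\ and H\"older continuous. For $C$ large, the function $\max(v/C,\log|2x|)$, extended by $\log|2x|$ outside the ball, defines a Monge-Amp\`ere measure on $\P^k$ with H\"older potential. It dominates $C^{-k}\nu$ near $0$, and we apply the above estimate to it.
\end{proof}

\section{Slowly moving targets on a compact curve}\label{s:targets}

No dynamics is involved in this section, and the implicit constants are absolute. Let $X$ be a compact connected Riemann surface of genus $g$ and let $y$ be a non-constant holomorphic map from $X$ to a projective space. Let $z,b_0,b_1,\ldots,b_q:X\to\P^1$ be pairwise distinct holomorphic maps, with $b_0$ constant and $q\geq3$. Denote by $Z_i$ the divisor $\{z=b_i\}$ and put
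$$\beta:=y^*\omega+\sum_{i=1}^q b_i^*\omega,\qquad A:=\int_X\beta,\qquad D:=\deg z,\qquad R:=D+g+q^{12}A.$$
When $A\ll D$, the divisors $Z_1,\ldots,Z_q$ have total degree close to $qD$. The estimates below save a factor $q$.

\begin{proposition}\label{p:targets}
The following properties hold.
\begin{enumerate}
\item Let $X'$ be the set where $b_0,\ldots,b_q$ take pairwise distinct values. Then
$$\sum_{i=1}^q\sum_{x\in X'}(\ord_xZ_i-1)^+\lesssim R.$$
\item Let $0<r<1$ and $B\geq1$. Let $\phi$ be a $\Cc^2$ function with $|\phi|\leq1$ and $|\ddc\phi|\leq B\beta$, such that $[b_i,b_j]\geq r$ on $\supp\phi$ for $0\leq i<j\leq q$. Then
$$\Big|\sum_{i=1}^q\langle[Z_i]-z^*\omega,\phi\rangle\Big|\lesssim R+Bq^6\log(2/r)\sqrt{A(A+D)}.$$
\end{enumerate}
\end{proposition}

Property (1) is a weak form of the theorem of Yamanoi \cite{Yam04} and McQuillan on small moving targets, see \cite{Gas} and, for polynomial dependence on $q$, \cite{Yam13}. Property (2) is an estimate of Ahlfors type. Since we need it uniformly in $X$ and in the targets, we give a direct proof of both.

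For constant targets, one would study the subharmonic function $\log|dz|$. We replace $dz$ by the derivative of $z$ in an affine frame attached to a target close to $z$, and we glue the different frames by taking a maximum. As in \cite{Yam04}, the frames follow the way the targets cluster.

After a rotation, $b_0=\infty$. In a local coordinate $t$, write $\beta=e^{2\rho}\,i\,dt\wedge d\bar t$. For a meromorphic 1-form $\Theta$ put $|\Theta|:=|\Theta/dt|e^{-\rho}$. The measure $\kappa:=\ddc\rho$ is globally defined and $\ddc\log|\Theta|=[{\rm div}\,\Theta]-\kappa$, so $\int\kappa=2g-2$. If $Y$ is a local lift of $y$, the density of $y^*\omega$ is proportional to $|Y\wedge Y'|^2/|Y|^4$, and similarly for the $b_i$. It follows that $\kappa\geq-2\beta$, and hence $\|\kappa\|\lesssim g+A$.

Let $\epsilon:=q^{-2}$ and $w(c):=\min(|c|,|c|^{-1})^\epsilon$. For any meromorphic function $c\not\equiv0$,
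\begin{equation}\label{eq:area}
\int_X\Big|\frac{dc}{c}\Big|^2w(c)^2\beta\lesssim q^2\deg c.
\end{equation}
For distinct indices $i,j$ in $\{1,\ldots,q\}$, define
$$h_i:=z-b_i,\qquad h:=\min_i|h_i|,\qquad \widetilde h:=\Big(\sum_i|h_i|^{-2}\Big)^{-1/2},\qquad c_{ij}:=\frac{h_i}{b_j-b_i},$$
$$\Theta_{ij}:=(b_j-b_i)\,dc_{ij}=dh_i-h_i\,d\log(b_j-b_i).$$
Note that $h/\sqrt q\leq\widetilde h\leq h$. Since $c_{ji}=1-c_{ij}$, we have $\Theta_{ji}=\Theta_{ij}$. Let $\tau$ run through the ratios $(b_l-b_i)/(b_j-b_i)$ with $i,j,l$ distinct, and put
$$S:=\max\Big(1,\max_\tau\Big|\frac{d\tau}{\tau}\Big|w(\tau)\Big),\qquad F:=24q^3\,\widetilde h\,S,\qquad E_{ij}:=|\Theta_{ij}|\,w(c_{ij})\Big(\frac{h}{|h_i|}\Big)^{3\epsilon}.$$
By \eqref{eq:area}, $\int S^2\beta\lesssim q^5A$. The function we study is
$$G:=\max\big(F,\ \max\{E_{ij}:\ |h_i|<3h,\ j\neq i\}\big).$$
It is defined outside the finite set $\Sigma$ formed by the zeros of $\beta$ and the zeros and poles of the $h_i$ and of the $b_i-b_j$.

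\begin{lemma}\label{l:glue}
Near each point of $X\setminus\Sigma$, the function $G$ is the maximum of $F$ and of a fixed family of functions $E_{ij}$.
\end{lemma}
\begin{proof}
Consider a point where $2h\leq|h_i|\leq4h$, and choose $j$ with $|h_j|=h$. We claim that $E_{il}\leq\max(E_{ji},F)$ there for every $l\neq i$. From $b_j-b_i=h_i-h_j$ we get $2/3\leq|c_{ij}|\leq2$ and $1/5\leq|c_{ji}|\leq1$. In particular, $|\Theta_{ij}|\leq5^\epsilon E_{ji}$. With $\tau:=(b_l-b_i)/(b_j-b_i)$ we have
$$c_{il}=c_{ij}/\tau,\qquad w(c_{il})\leq 2w(\tau),\qquad \Theta_{il}=\Theta_{ij}-h_i\,d\tau/\tau.$$
Therefore,
$$E_{il}\leq8^{-\epsilon}|\Theta_{ij}|+8hS\leq(5/8)^\epsilon E_{ji}+8hS.$$
As $1-(5/8)^\epsilon\geq3\epsilon/8$ and $8hS\leq(3\epsilon/8)F$, the claim follows.

So the indices $i$ with $3h\leq|h_i|\leq4h$ can be added to the maximum without changing it. Near a point $x_0$, we can thus use all the $i$ such that $|h_i(x_0)|<\frac72h(x_0)$.
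\end{proof}

\begin{lemma}\label{l:mass}
The distribution $\ddc\log G$ is a measure on $X$ of total variation $\lesssim R$.
\end{lemma}
\begin{proof}
Let $c$ run through the functions $c_{ij}$ and $\tau$, and consider the positive measure
$$\nu_0:=2\beta+\epsilon\sum_c\big(\ddc\big|\log|c|\big|\big)^++3\epsilon\sum_i\Big(\ddc\max_j\log\Big|\frac{h_i}{h_j}\Big|\Big)^+.$$
Each of these Laplacians has integral zero, and its negative part is bounded by the zeros and poles of the functions involved. By the choice of $\epsilon$, we get $\|\nu_0\|\lesssim D+qA$. Let $v:=[h_1^{-1}:\cdots:h_q^{-1}]$. Outside $\Sigma$, and omitting the $E_{ij}$ which vanish identically, we have
$$\ddc\log E_{ij}+\kappa\geq-\nu_0,\qquad \ddc\log F+\kappa\geq-\nu_0-v^*\omega.$$
Outside the closed set $\{G=F\}$, the function $F$ can be dropped from the maximum. So Lemma \ref{l:glue} gives
\begin{equation}\label{eq:lower}
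\ddc\log G+\kappa\geq-\nu_0-\mathbf 1_{\{G<2F\}}v^*\omega\qquad\text{on }X\setminus\Sigma.
\end{equation}

We estimate the last term. At a point where $|h_j|=h$, we have $v^*\omega\lesssim\sum_{l\neq j}|d(h_j/h_l)|^2\beta$. With $c:=c_{jl}$, we have $h_j/h_l=c/(c-1)$ and $|c-1|\geq\max(|c|,1/2)$. Hence
$$|d(h_j/h_l)|\leq4\,|dc/c|\,w(c)=4E_{jl}/h\leq4G/h.$$
On $\{G<2F\}$ this is $\lesssim q^3S$. So the last term of \eqref{eq:lower} has mass $\lesssim q^7\int S^2\beta\lesssim q^{12}A$.

Now let $x\in\Sigma$ and let $t$ be a coordinate centered at $x$. If $x$ is a pole of some $h_i$, or a zero or pole of some $b_i-b_j$, let $n_x$ be 1 plus the largest pole order of the $h_i$ at $x$. Otherwise, let $n_x:=0$. The definitions give $Ge^\rho=O(|t|^{-n_x})$, and $\sum n_x\lesssim D+q^2A$. By the removable singularity theorem for subharmonic functions, \eqref{eq:lower} holds on $X$ after subtracting $\sum n_x\delta_x$ from its right-hand side. Thus, the negative part of $\ddc\log G$ has mass $\lesssim R$. The positive part has the same mass.
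\end{proof}

\begin{proof}[Proof of Proposition \ref{p:targets}]
(1) Let $x\in X'$ be a zero of $h_i$ of order $s$. Near $x$, only the index $i$ occurs in the definition of $G$, so $Ge^\rho=O(|t|^{s-1})$. Hence $\ddc\log G+\kappa$ has an atom of mass at least $s-1$ at $x$. We conclude using Lemma \ref{l:mass}.

(2) We have
$$1\leq G/h\lesssim q^3S+\max_{i,j}|dc_{ij}/c_{ij}|\,w(c_{ij}).$$
By \eqref{eq:area} and the Cauchy-Schwarz inequality, $\int\log(G/h)\,\beta\lesssim q^6\sqrt{A(A+D)}$. Writing $\log h=\log G-\log(G/h)$ and using Lemma \ref{l:mass}, we obtain
\begin{equation}\label{eq:defect}
\Big|\int\log h\ \ddc\phi\Big|\lesssim R+Bq^6\sqrt{A(A+D)}.
\end{equation}
On $\supp\phi$, at most one of the distances $[z,b_i]$ is smaller than $r/2$, and $|b_i|\leq1/r$. So on this set
$$\sum_{i=1}^q\log[z,b_i]=\log h-\tfrac12\log(1+|z|^2)+O\big(q\log(2/r)\big).$$
We integrate this identity against $\ddc\phi$. The Poincar\'e-Lelong formula gives $\ddc\log[z,b_i]=[Z_i]-z^*\omega-b_i^*\omega$, and $\ddc\log(1+|z|^2)$ has total variation $4D$. The result follows from \eqref{eq:defect}.
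\end{proof}

\section{Inverse branches as moving targets}\label{s:branch}

In this section we consider one relation $a^{[n]}=a^{[m]}$, of period $\ell:=n-m$, and the compact set $K_0\subset\Lambda^0$. Fix a constant $L\geq 3$. It will be chosen large, depending only on the family and on $K_0$.

Given a large integer $J_0\leq n/L$, we define integers $J,m'$ and an equation $P(\lambda,z)=0$ as follows.
\begin{enumerate}
\item[(I)] If $\ell\leq J_0/2$, put $J:=J_0$ and $m':=0$. The equation is $f_\lambda^J(z)=f_\lambda^{J-\ell}(z)$. The \emph{targets} are its roots which are not in $\Ec_\lambda$.
\item[(II)] Otherwise, put $J:=\lfloor J_0/(2L)\rfloor$ and $m':=m$. The equation is $f_\lambda^J(z)=a^{[m]}(\lambda)$. The \emph{targets} are all its roots.
\end{enumerate}
Put $N:=n-J$ and denote the targets by $b_1,\ldots,b_\delta$, repeated according to multiplicity. In both cases, $H(a,m,n)$ is the divisor where $a^{[N]}$ hits a target, and
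\begin{equation}\label{eq:param}
\frac{J_0}{3L}\leq J\leq J_0,\qquad m'+LJ\leq n,\qquad \Delta(m,n)=\delta d^N\big(1+O(d^{-J})\big).
\end{equation}
The polynomial $P$ has degree $\lesssim d^J$ in $z$ and $\lesssim d^{J+m'}$ in $\lambda$.

Choose the coordinate on $\P^1$ once and for all, so that $\infty$ is not identically a root of any of these countably many equations. Multiply the leading coefficient of $P$ by its first subdiscriminant which does not vanish identically on $\Lambda$. This polynomial has degree $\lesssim d^{2J+m'}$, and we denote its zero set by $V$. Outside $V$, the roots of $P$ are locally finite holomorphic functions with constant multiplicities. On $V$, either $P$ has a multiple root or $\infty$ is a root.

We will need to perturb the relation. Let $\sigma$ be a rotation of $\P^1$ and put $z:=\sigma\circ a^{[N]}$. Then $z^*\omega=\omega_{a,N}$. When $\sigma$ is the identity and $z$ hits a target, the point $a^{[m]}(\lambda)$ is periodic and is not in $\Ec_\lambda$. So, for $\sigma$ close enough to the identity,
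\begin{equation}\label{eq:far}
\dist(a^{[m]}(\lambda),\Ec_\lambda)>2\epsilon_0\quad\text{whenever $\lambda\in K_0$ and $z(\lambda)$ is a target}.
\end{equation}
We only use such rotations. Our estimates are uniform in $\sigma$.

\begin{proposition}\label{p:curve}
If $L$ is large enough, there is $c>0$ with the following property. Let $C\not\subset V$ be an irreducible algebraic curve in $\Lambda$ and let $X$ be the normalization of its closure in $\P^M$. Let $\Sigma\subset X$ be a finite set containing the points over $V$ and over infinity, and assume that
$$g(X)+\#\Sigma\lesssim d^N\deg C.$$
Let $\mu_C$ be the sum, over $1\leq i\leq\delta$, of the Dirac masses at the simple zeros of $z-b_i$ in $X\setminus\Sigma$. Then, for $\phi$ supported by $K_0$ with $\|\phi\|_{\Cc^2}\leq1$,
$$\Big|\frac1\delta\langle\mu_C,\phi\rangle-\int_C\phi\,\omega_{a,N}\Big|\lesssim e^{-cJ}d^N\deg C.$$
\end{proposition}
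\begin{proof}
Let $\widehat X\to X$ be the cover, of degree $s$, on which $P$ splits. It is unramified outside $\Sigma$. Put $E:=sd^N\deg C$ and $y:=(\lambda,a^{[m']})$, composed with the Segre embedding. The genus of $\widehat X$ and the degree of $z$ on it are $\lesssim E$. By \eqref{eq:param}, the degrees of $y$ and of each $b_i$ on $\widehat X$ are
\begin{equation}\label{eq:slow}
\lesssim sd^{J+m'}\deg C\leq d^{-(L-2)J}E.
\end{equation}
If $z\equiv b_i$ for some $i$, then $\mu_C=0$ and the result follows from \eqref{eq:slow}. We can therefore assume that the divisors $Z_i:=\{z=b_i\}$ on $\widehat X$ are defined. They have degree $\lesssim E$.

In case (I), let $\psi:=1$. In case (II), let $\psi$ be a fixed smooth function of $(\lambda,a^{[m]})$ with values in $[0,1]$. We ask that it vanish where $\dist(a^{[m]},\Ec_\lambda)\leq\epsilon_0$ and equal 1 where this distance is at least $2\epsilon_0$. On $\supp(\phi\psi)$, the targets form a union of fibers of $f_\lambda^j$, for some $J/2\leq j\leq J$, over points at distance at least $\epsilon_0$ from $\Ec_\lambda$. By Lemma \ref{l:spread}, there are constants $C_1>c_1>0$, independent of $L$, such that, with $r:=e^{-C_1J}$ and $q:=\lfloor e^{c_1J}\rfloor$,
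\begin{equation}\label{eq:spread}
\text{every disc of radius $2r$ contains $\lesssim q^{-3}\delta$ targets at each point of $\supp(\phi\psi)$}.
\end{equation}

Choose independently and uniformly at random a point $b_0\in\P^1$ and indices $i_1,\ldots,i_q$ in $\{1,\ldots,\delta\}$. Put $i_0:=0$ and
$$\chi:=\prod_{0\leq j<l\leq q}\theta\big([b_{i_j},b_{i_l}]/r\big),$$
where $\theta$ is a smooth non-decreasing function equal to 0 on $[0,1]$ and to 1 on $[2,\infty)$. By \eqref{eq:spread}, at each point of $\supp(\phi\psi)$ we have $\chi=1$ with probability $1-O(1/q)$. This remains true if one of the indices is fixed.

We apply Proposition \ref{p:targets} to $b_0,b_{i_1},\ldots,b_{i_q}$ and to the function $\phi\psi\chi$. If two of these maps coincide, then $\chi=0$ and there is nothing to estimate. We can take $B\lesssim q^4r^{-2}$, and $A\lesssim qd^{-(L-2)J}E$ by \eqref{eq:slow}. So for $L$ large, both bounds in that proposition are $\lesssim E$. Taking expectations, dividing by $q$ and using $\deg Z_i\lesssim E$, we get
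\begin{equation}\label{eq:average}
\Big|\frac1\delta\sum_{i=1}^\delta\langle[Z_i],\phi\psi\rangle-\int_{\widehat X}\phi\psi\,z^*\omega\Big|\lesssim\frac Eq,\qquad
\frac1\delta\sum_{i=1}^\delta\sum_{x\in\supp(\phi\psi)}(\ord_xZ_i-1)^+\lesssim\frac Eq.
\end{equation}

The factor $\psi$ can be removed. Indeed, $\psi=1$ on the $Z_i$ over $K_0$, by \eqref{eq:far}. Moreover, the maps $(\lambda,w)\mapsto f_\lambda^j(w)$ form a normal family on $\{\dist(w,\Ec_\lambda)<3\epsilon_0\}$. So $z^*\omega\lesssim y^*\omega$ on the support of $\phi(1-\psi)$, and \eqref{eq:slow} applies.

Finally, there are $\lesssim E$ points of $\widehat X$ over $\Sigma$. By \eqref{eq:spread}, each of them which is in $\supp(\phi\psi)$ belongs to $\lesssim q^{-3}\delta$ of the $Z_i$. Together with the second estimate in \eqref{eq:average}, this allows us to discard these points and the multiple zeros at a cost $O(E/q)$. Dividing by $s$ gives the proposition.
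\end{proof}

\section{Construction of transverse intersections}\label{s:transverse}

We return to the $p$ relations and order them so that $n_*=n_1\leq\cdots\leq n_p$. Fix constants $\zeta_i>0$ with $\zeta_1\leq1/L$ and $\zeta_{i+1}\leq\zeta_i/(6L)$, to be decreased later. We apply Section \ref{s:branch} to the $i$-th relation with $J_0:=\lfloor\zeta_in_*\rfloor$, for $n_*$ large. This gives objects $J_i,m_i',N_i,P_i,V_i,\sigma_i,z_i$. Since $J_1\geq\cdots\geq J_p$, we have
\begin{equation}\label{eq:order}
2J_i+m_i'\leq N_i\leq N_j\qquad\text{for }i\leq j.
\end{equation}

\begin{definition}\rm
Consider the points of $\Lambda\setminus(V_1\cup\cdots\cup V_j)$ at which, for each $i\leq j$, the function $z_i$ equals a target $b^{(i)}$ of the $i$-th relation, and at which the $j$ differentials $d(z_i-b^{(i)})$ are independent. They form a smooth quasi-projective variety of codimension $j$. We denote by $W_j$ its closure, each component being weighted by the product of the multiplicities of the roots $b^{(i)}$. We also put $W_0:=\Lambda$.
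\end{definition}

The $i$-th perturbed relation has an equation of degree $\lesssim d^{n_i}$. So B\'ezout's theorem for proper components \cite[\S12.3]{Ful} gives
\begin{equation}\label{eq:degree}
\deg W_j\lesssim\Delta_j:=\prod_{i\leq j}\Delta(m_i,n_i),\qquad\deg Z\lesssim\Delta.
\end{equation}

Fix $1\leq j\leq p$, a linear map $\pi:\C^M\to\C^{k-j}$ and a generic point $t\in\C^{k-j}$. By Sard's theorem, $\pi^{-1}(t)$ meets $W_j$ transversally, at finitely many points of the smooth locus described above. It meets $W_{j-1}$ along a curve, possibly empty. Let $C$ be an irreducible component of this curve and $X$ the normalization of its closure. Along $C$, outside the $V_i$ with $i<j$, consider the $(k-1)$-form
$$\vartheta:=d\pi_1\wedge\cdots\wedge d\pi_{k-j}\wedge d(z_1-b^{(1)})\wedge\cdots\wedge d(z_{j-1}-b^{(j-1)})$$
of the ambient space $\Lambda$. It does not vanish identically along $C$. Let $\Sigma_C\subset X$ consist of the points over infinity, the points over $V_1\cup\cdots\cup V_{j-1}$ and the zeros of $\vartheta$.

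\begin{lemma}\label{l:genus}
We have $g(X)+\#\Sigma_C\lesssim d^{N_j}\deg C$.
\end{lemma}
\begin{proof}
Let $u$ be a generic linear function on $\C^M$. Evaluating $du\wedge\vartheta$ on a fixed regular frame $\partial_1,\ldots,\partial_k$ of the tangent bundle of $\Lambda$, we obtain a non-zero meromorphic function $\Xi$ on $X$. We first bound its degree.

The functions $\partial_lz_i$ are rational of degree $\lesssim d^{N_i}$ on $\Lambda$. On $X$, the function $z_i=b^{(i)}$ is a root of $P_i$, so its degree is $\lesssim d^{J_i+m_i'}\deg C$. If $s$ is the multiplicity of this root, implicit differentiation gives
$$\partial_lb^{(i)}=-\frac{\partial_l\partial_z^{s-1}P_i}{\partial_z^sP_i}(\lambda,b^{(i)}),$$
which has degree $\lesssim d^{2J_i+m_i'}\deg C$ on $X$. By \eqref{eq:order}, we get $\deg\Xi\lesssim d^{N_j}\deg C$. The multiplicities of the branches of $C$ at the points of $V_1\cup\cdots\cup V_{j-1}$ also have sum $\lesssim d^{N_j}\deg C$, by B\'ezout's theorem. This proves the bound on $\#\Sigma_C$.

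For the genus, we count the zeros of $du$ on $X$. There are none over infinity. At a point over some $V_i$ with $i<j$, the order of $du$ is less than the multiplicity of the branch, because $u$ is generic. Let $x$ be any other point and let $v$ be the derivative of a local parametrization of the branch at $x$. Since $\vartheta$ annihilates $v$, contracting $du\wedge\vartheta$ with $v$ gives
$$\ord_xdu+\ord_x\vartheta=\ord_x\Xi+\ord_xv.$$
If $\vartheta(x)\neq0$, the branch is smooth and $\ord_xv=0$. Otherwise, the coefficients of $\vartheta$ are local holomorphic functions on $\Lambda$ which vanish at the image of $x$. Their order along the branch is then at least its multiplicity $\ord_xv+1$. In both cases $\ord_xdu\leq\ord_x\Xi$. It follows that $2g(X)-2\lesssim d^{N_j}\deg C$.
\end{proof}

Write $W_{j-1}=W_{j-1}'+W_{j-1}''$, where $W_{j-1}''$ is the sum of the components contained in $V_j$.

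\begin{proposition}\label{p:step}
There is $c>0$ such that, for every $(k-j,k-j)$-form $\Phi$ supported by $K_0$ with $\|\Phi\|_{\Cc^2}\leq1$,
$$\Big|\Big\langle\frac{[W_j]}{\Delta_j}-\frac{[W_{j-1}']}{\Delta_{j-1}}\wedge d^{-N_j}\omega_{a_j,N_j},\ \Phi\Big\rangle\Big|\lesssim e^{-cJ_j}.$$
\end{proposition}
\begin{proof}
By linearity, we can assume that $\Phi=\phi\,\pi^*\Omega$, where $\pi$ belongs to a fixed finite family of linear maps and $\Omega$ is the volume form of $\C^{k-j}$. For generic $t$, no component $C$ of $W_{j-1}'\cap\pi^{-1}(t)$ is contained in $V_j$. Let $\Sigma$ be the union of $\Sigma_C$ and of the points over $V_j$. By Lemma \ref{l:genus} and \eqref{eq:order}, Proposition \ref{p:curve} applies to $C$, $\Sigma$ and the $j$-th relation.

Outside $\Sigma$, a zero of $z_j-b^{(j)}$ on $C$ is simple exactly when $\vartheta\wedge d(z_j-b^{(j)})\neq0$. Hence the measures $\mu_C$, with the weights coming from $W_{j-1}$, add up to the slice of $[W_j]$ at $t$. We sum the estimates of Proposition \ref{p:curve} over $C$ and integrate over the bounded set $\pi(K_0)$. The result follows from \eqref{eq:param} and \eqref{eq:degree}.
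\end{proof}

\section{Equidistribution of orbit relations}

We can now prove the results of the introduction. Put $T^{(j)}:=T_{a_1}\wedge\cdots\wedge T_{a_j}$. Choose compact sets $K\subset K_p\Subset\cdots\Subset K_0\subset\Lambda^0$. By \eqref{eq:degree}, all our normalized cycles have bounded mass, so we only need to consider large $n_*$. For the same reason, by regularizing the test form, an exponential estimate for $\Cc^3$ forms gives one for $\Cc^\alpha$ forms on a slightly smaller compact set, with exponent proportional to $\alpha$.

\begin{lemma}\label{l:induction}
The constants $\zeta_i$ can be chosen so that, for $0\leq j\leq p$, there is $\xi_j<1$ with
$$\Big|\Big\langle\frac{[W_j]}{\Delta_j}-T^{(j)},\Phi\Big\rangle\Big|\lesssim\xi_j^{n_*}\|\Phi\|_{\Cc^3}$$
for every $\Phi$ supported by $K_j$, uniformly in the rotations $\sigma_i$.
\end{lemma}
\begin{proof}
The case $j=0$ is trivial. Assume that $\zeta_1,\ldots,\zeta_{j-1}$ have been chosen and that the estimate holds for $j-1$. Let $\|\Phi\|_{\Cc^3}\leq1$, and drop the index $j$ from $a,J,N,m,m',V$. By \eqref{eq:green}, for every effective cycle $W$ of codimension $j-1$,
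\begin{equation}\label{eq:parts}
\langle[W]\wedge d^{-N}\omega_{a,N},\Phi\rangle=\langle[W],\,a^*\omega\wedge\Phi+g_a\ddc\Phi\rangle+O(d^{-N}\deg W).
\end{equation}
The test form on the right is H\"older continuous. So the induction hypothesis shows that
$$\Delta_{j-1}^{-1}\langle[W_{j-1}]\wedge d^{-N}\omega_{a,N},\Phi\rangle-\langle T^{(j)},\Phi\rangle$$
is exponentially small in $n_*$. In view of Proposition \ref{p:step}, it remains to show that the contribution of $W''_{j-1}$ is exponentially small. We distinguish two cases.

Assume that $m'\leq2J$. Then $V$ is defined by a polynomial of degree at most $D$, with $D$ a constant times $d^{4J}$. Take a cut-off function which equals 1 on $V\cap K_j$, is supported by $K_{j-1}\cap\Tub(V;D^{-\kappa_0})$, and has $\Cc^3$ norm $\lesssim D^{3\kappa_0}$. By the induction hypothesis and Lemma \ref{l:tube}, the mass of $\Delta_{j-1}^{-1}[W''_{j-1}]$ on $K_j$ is
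$$\lesssim D^{-1}+D^{3\kappa_0}\xi_{j-1}^{n_*}.$$
This is exponentially small if $\zeta_j$ is small enough, and we conclude by \eqref{eq:parts}.

Assume now that $m'>2J$. We are then in case (II), and $m'=m$. Let $C\subset V$ be an irreducible curve. On $C$, the point $a^{[m]}$ is either a critical value of $f^J$ or $f^J(\infty)$. A critical value of $f^J$ has the form $f^i(c)$, where $i\leq J$ and $c$ is a critical point of $f$, defined on a cover of $C$ of bounded degree. Hence $a^{[m]}$ has degree $\lesssim d^J\deg C$ on $C$, and
$$\int_C\omega_{a,N}\lesssim d^{N-m+J}\deg C\leq d^{N-J}\deg C.$$
Slicing as in Proposition \ref{p:step}, we see that the contribution of $W''_{j-1}$ is $O(d^{-J})$.
\end{proof}

To obtain the convergence across $\Lambda\setminus\Lambda^0$, we need a global count. The comparison of masses used below is the one underlying the formula of Gauthier-Vigny for geometric canonical heights \cite{GV19}.

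\begin{lemma}\label{l:count}
We have $\limsup_{n_*\to\infty}\Delta^{-1}\deg Z\leq\int_\Lambda T^{(p)}\wedge\omega^{k-p}<\infty$.
\end{lemma}
\begin{proof}
Fix an integer $\ell_0$. Using Segre and Veronese embeddings, we write $H(a_i,m_i,n_i)$ as the pull-back of a hyperplane by a regular map $R_i$ from $\Lambda$ to a projective space. If $\ell:=n_i-m_i\geq\ell_0$, we use the diagonal of $\P^1\times\P^1$ and get
$$R_i^*\omega=\omega_{a_i,n_i}+\omega_{a_i,m_i}.$$
Otherwise, we use the equation of the fixed points of $f^\ell$ outside $\Ec$ and get
$$R_i^*\omega=(d^\ell+1-e)\,\omega_{a_i,m_i}+C\omega,$$
where $C$ depends on $\ell_0$. Isolated intersection points persist when the hyperplanes are moved. So Crofton's formula gives $\deg Z\leq\int_\Lambda\bigwedge_iR_i^*\omega\wedge\omega^{k-p}$. By B\'ezout's theorem, any product of $k$ forms among $\omega$ and the $d^{-N}\omega_{a_i,N}$ has bounded integral. Hence
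$$\frac{\deg Z}{\Delta}\leq\int_\Lambda\bigwedge_id^{-s_i}\omega_{a_i,s_i}\wedge\omega^{k-p}+O(d^{-\ell_0})+o(1),$$
for some integers $s_i\geq n_*-\ell_0$.

Let $\varphi:=\frac12\log(1+|\lambda|^2)$ and $\chi_t:=\chi(\varphi/t)$ for $t\geq1$, where $\chi$ is a smooth non-increasing function equal to 1 on $[0,1]$ and to 0 on $[2,\infty)$. Take a smooth convex function $\gamma$, constant on $[3,\infty)$, with $\gamma''\geq1$ on $[0,2]$. For $C'$ large, the form $\beta_t:=C'\omega+\ddc(t\gamma(\varphi/t))$ is smooth and positive on $\P^M$, it is cohomologous to $C'\omega$, and $\pm\ddc\chi_t\lesssim\beta_t/t$.

Multiply the last integrand by $\chi_t$ and replace the $s_i$, one at a time, by a larger integer $s$. By Stokes' formula and \eqref{eq:growth}, the integral changes by $O(d^{-\min s_i})$, uniformly in $s$ and $t$. Letting $s\to\infty$ and then $t\to\infty$, we see that the last integral equals $\int_\Lambda T^{(p)}\wedge\omega^{k-p}+O(d^{-\min s_i})$. We conclude by letting $n_*\to\infty$ and then $\ell_0\to\infty$.
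\end{proof}

\begin{proof}[End of the proof of Theorem \ref{t:main}]
Let $W^-$ be the cycle $W_p$ obtained when all the $\sigma_i$ are the identity. By construction, $W^-\leq Z^\pitchfork$.

Stratify $\Lambda$ so that the targets are locally holomorphic on each stratum. Rotations act transitively on $\P^1$. So, by Sard's theorem, for almost every $(\sigma_i)$ the perturbed equations are transverse on each stratum. For such rotations, $W_p$ is the whole intersection cycle of the perturbed divisors. Take a sequence of them tending to the identity and let $W^+$ be a limit value of the currents $[W_p]$. Near a generic point of a component of $Z$, the unperturbed intersection is proper, so it is the limit of the perturbed ones. Therefore,
$$[W^-]\leq[Q]\leq W^+.$$
Both $[W^-]$ and $W^+$ satisfy the estimate of Lemma \ref{l:induction}. In particular, the positive current $W^+-[W^-]$ has mass $\lesssim\xi_p^{n_*}\Delta$ on compact subsets of the interior of $K_p$. We may assume that $K\Subset K_p$, and the second assertion of the theorem follows.

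Now let $S$ be a limit value of $\Delta^{-1}[Q]$ on $\Lambda$. We have just seen that $S=T^{(p)}$ on $\Lambda^0$. The current $T^{(p)}$ has no mass on $\Lambda\setminus\Lambda^0$ because its potentials are locally bounded. So $S\geq T^{(p)}$. By Lemma \ref{l:count}, the mass of $S$ does not exceed that of $T^{(p)}$. Thus $S=T^{(p)}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
Since $\omega_{a,N}\wedge\omega_{a,N}=0$ and the potentials in \eqref{eq:green} converge locally uniformly, $T_a\wedge T_a=0$. So $T_\bif^p$ is the sum of the currents $T_{c_{j_1}}\wedge\cdots\wedge T_{c_{j_p}}$ with distinct indices. It is enough to apply Theorem \ref{t:main} to each term, with $Q=Z$ and with $Q=Z^\pitchfork$.
\end{proof}

\begin{conjecture}
The exponential estimate of Theorem \ref{t:main} holds on every compact subset of $\Lambda$, with a constant $\xi$ depending only on $d$ and $p$.
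\end{conjecture}

\end{document}
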